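\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bsigma}{\bm{\sigma}}
\newcommand{\bG}{\bm{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\Ealg}{E_{\mathrm{ALG}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The $t^{-2/3}$ law and full aging for gradient flow in the spherical pure $p$-spin,\\ and the price of algorithmic stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long-time scales of randomly initialized gradient flow in the spherical pure $p$-spin model, for every $p\ge3$, in the limit of large dimension. The energy at time $t$ falls short of the algorithmic threshold by an amount of exact order $t^{-2/3}$, as conjectured in statistical physics. The correlation between times $t\le s$ lies between two fixed powers of $t/s$, up to constant factors. Hence the time needed to forget the current state is proportional to the age of the system. We also show that, in any spherical mixture with an interaction of degree at least three, a Lipschitz algorithm of average sensitivity $S$ misses the threshold by at least a constant times $1/\log^2 S$. Gradient flow attains this bound in the pure model.
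\end{abstract}

\section{Introduction and main results}

Let $\bG=(g_{i_1,\dots,i_k})\in\R^M$ have independent standard Gaussian entries, and define on the ball of radius $\sqrt N$ in $\R^N$ the Hamiltonian
\[
H_N(\bsigma)=\sum_{k=2}^P\frac{\gamma_k}{N^{(k-1)/2}}\sum_{i_1,\dots,i_k=1}^N g_{i_1,\dots,i_k}\sigma_{i_1}\cdots\sigma_{i_k}\,,
\]
with mixture function $\xi(x)=\sum_k\gamma_k^2x^k$. The supremum of the energies $H_N/N$ reached by algorithms that are Lipschitz in $\bG$, with a constant independent of $N$, is
\[
\Ealg=\int_0^1\sqrt{\xi''(q)}\,\rmd q\,;
\]
see \cite{Subag,HS1,HS2}. Our main subject is the pure model $\xi(x)=x^p$ with $p\ge3$, for which $\Ealg=2\sqrt{(p-1)/p}$.

In this model the Gibbs measure is predicted to shatter at an energy strictly below $\Ealg$ \cite{CHS}, and shattering was established for large $p$ and large enough inverse temperature in \cite{AMS}. El Alaoui \cite{EA} derived shattering from a soft overlap gap property, and showed that this property confines Lipschitz algorithms to rare solutions. He also observed that on the sphere, for large $p$, his criterion applies only above $\Ealg$. It therefore leaves open how stable algorithms behave in the part of the shattered phase that they can reach. We study this question at the top of that range, starting with the most basic algorithm, the gradient flow
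\begin{equation}\label{eq:flow}
\dot{\bsigma}_t=\nabla H_N(\bsigma_t)-\frac{pH_N(\bsigma_t)}{N}\,\bsigma_t\,.
\end{equation}
The initial point lies on the sphere of radius $\sqrt N$ and is independent of $\bG$. The limits in probability
\[
E(t)=\lim_{N\to\infty}\frac{H_N(\bsigma_t)}{N}\,,\qquad C(s,t)=\lim_{N\to\infty}\frac{\la\bsigma_s,\bsigma_t\ra}{N}
\]
exist and are governed by the Cugliandolo--Kurchan equations at zero temperature; see Section~\ref{sec:prelim}.

\paragraph{Relaxation to the threshold.}
Cugliandolo and Kurchan \cite{CK} predicted that $E(t)\to\Ealg$. Numerical integration and heuristic arguments indicate that the gap closes like $t^{-2/3}$ \cite{FFR,FMZ}, and Folena and Zamponi \cite{FZ} conjectured that this exponent is exact for $p=3$. We prove that it is exact for all $p\ge3$.

\begin{theorem}\label{thm:energy}
Let $\xi(x)=x^p$, $p\ge3$. There are $c,K>0$ depending only on $p$ such that for all $t\ge0$,
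\[
c\,(1+t)^{-2/3}\le \Ealg-E(t)\le K(1+t)^{-2/3}\,.
\]
\end{theorem}

Thus gradient flow needs a time of exact order $\eps^{-3/2}$ to come within $\eps$ of the threshold. The problem of bounding this time is raised in \cite{Subag}. The closest earlier result is due to Sellke \cite{Sellke}, who proved that Langevin dynamics reaches $\Ealg$ in the limit of low temperature, improving on the energy bounds of \cite{BGJ}. His proof uses the noise to leave saddle points, and he notes that it does not show that gradient flow reaches $\Ealg-\eps$ in a time independent of $N$.

\paragraph{Aging.}
The second prediction of \cite{CK} is that the system ages: the older it is, the longer it takes to decorrelate. The asymptotic equations behind this prediction are invariant under reparametrizations of time, so they do not say how the decorrelation time depends on the age. This has been studied by numerical and matching methods \cite{KL,AL}. The case in which the two are proportional is called \emph{full}, or simple, aging. We show that it is the one that occurs.

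\begin{theorem}\label{thm:aging}
Let $\xi(x)=x^p$, $p\ge3$. There are $c,K,\nu>0$ depending only on $p$ such that for all $0\le t\le s$,
\[
c\Big(\frac{1+t}{1+s}\Big)^{\nu}\le C(s,t)\le K\Big(\frac{1+t}{1+s}\Big)^{2/(3p)}\,.
\]
In particular, along any sequence of times $s\ge t\ge1$, we have $C(s,t)\to0$ if and only if $s/t\to\infty$.
\end{theorem}

On these time scales, aging was proved for $p=2$ in \cite{BDG1}, where the dynamics can be solved by diagonalizing the disorder. For $p\ge3$, the long-time analysis of \cite{DGM} concerns high temperature, where there is no aging.

\paragraph{The price of stability.}
The lower bound in Theorem~\ref{thm:energy} reflects an obstruction common to all stable algorithms. By a \emph{Lipschitz algorithm} we mean a sequence of maps $\mA=(\mA_N)$ from $\R^M$ to the ball of radius $\sqrt N$ that are $L$-Lipschitz in Euclidean norm for some fixed $L$. Its \emph{average sensitivity} is
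\[
S(\mA)=\limsup_{N\to\infty}\frac1N\,\E\|\nabla\mA_N(\bG)\|_F^2\le L^2\,.
\]

\begin{theorem}\label{thm:stable}
Let $\xi$ be any mixture with $\gamma_k\neq0$ for some $k\ge3$. There is $c=c(\xi)>0$ such that every Lipschitz algorithm satisfies
\begin{equation}\label{eq:price}
\limsup_{N\to\infty}\frac1N\,\E H_N(\mA_N(\bG))\le \Ealg-\frac{c}{\log^2(2+S(\mA))}\,.
\end{equation}
In the pure case, for each $t\ge1$ and deterministic $\bsigma_0$, the map $\bG\mapsto\bsigma_t$ agrees with probability tending to one with a Lipschitz algorithm such that $ct^{1/3}\le\log(2+S(\mA))\le Kt^{1/3}$, where $K=K(p)$. Hence \eqref{eq:price} is sharp up to the value of $c$.
\end{theorem}

This is a quantitative form of the spherical case of the hardness theorem of Huang and Sellke \cite{HS1,HS2}. It says that coming within $\eps$ of the threshold requires a Lipschitz constant exponentially large in $\eps^{-1/2}$. The proof does not use an overlap gap property. It is based on the Hermite expansion of the algorithm, which appears in \cite{HS1,EA} in the study of its correlation function.

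\begin{remark}
In all three theorems $N\to\infty$ first. The dynamical results concern zero temperature only. We do not prove that $C(\lambda t,t)$ converges as $t\to\infty$, and the two exponents in Theorem~\ref{thm:aging} do not match. For $p=3$, the decay $C(s,0)\approx s^{-3/8}$ is conjectured in \cite{FZ}.
\end{remark}

\paragraph{Three inequalities on trees.}
We represent the limit of \eqref{eq:flow} as a deterministic gradient flow $x_t$ in a Hilbert space with a basis indexed by trees. Tree expansions of iterative algorithms are well established for matrix models \cite{BLM,MW,JP}. What matters here is that all coordinates of $x_t$ are nonnegative. Write $D(t)=\Ealg-E(t)$, and let $\mathcal M(t)$ be the mean number of leaves under the probability distribution $x_t^2$. We prove
\begin{equation}\label{eq:three}
D'\le-cD^{5/2}\,,\qquad (\log \mathcal M)'\le 2pD\,,\qquad D\ge \frac{c}{\log^2(2\mathcal M)}\,.
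\end{equation}
The first inequality rests on positivity, through a sine test function of the kind used for reaction--diffusion fronts \cite{AW}. It gives $D\lesssim t^{-2/3}$. The second then gives $\log\mathcal M\lesssim t^{1/3}$, and the third gives the matching lower bound on $D$. For Theorem~\ref{thm:aging} we show in addition that the component of $x_t$ on smaller trees keeps its direction for a time proportional to $t$.

\section{Preliminaries}\label{sec:prelim}

We consider the pure model, except in Lemma~\ref{lem:deficit} and in the proof of \eqref{eq:price}. The constants $c,K$ depend only on $\xi$, unless a subscript indicates otherwise, and may change from line to line. Set
\[
w(q)=\sqrt{\xi''(q)}\,,\qquad \omega=w(1)\,,\qquad d=p-1\,.
\]
In the pure model $p\Ealg=2\omega$ and $\int_0^qw=\Ealg\,q^{p/2}$.

Let $\mathbb T$ be the set of finite rooted plane trees in which each vertex has $0$ or $d$ children. A tree is either the single vertex $\bullet$, or has the form $T=[T_1,\dots,T_d]$, where the $T_i$ are the subtrees below the root. Its \emph{degree} $|T|$ is its number of internal vertices, so that $|T|=1+\sum_i|T_i|$. For $x\in\ell^2(\mathbb T)$ define
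\[
\eta(x)(\bullet)=0\,,\qquad \eta(x)([T_1,\dots,T_d])=\sqrt p\,\prod_{i=1}^dx(T_i)\,,\qquad \sH(x)=\la x,\eta(x)\ra\,.
\]
Writing $\eta'(x)$ for the differential of $\eta$, we have $\nabla\sH(x)=\eta(x)+\eta'(x)^*x$. The first identity below is immediate, and the other two follow by differentiating it:
\begin{equation}\label{eq:gram}
\begin{gathered}
\la\eta(x),\eta(y)\ra=\xi'(\la x,y\ra)\,,\qquad \eta'(x)^*\eta(y)=\xi''(\la x,y\ra)\,y\,,\\
\|\eta'(x)u\|^2=\xi''(\|x\|^2)\|u\|^2+\xi'''(\|x\|^2)\la x,u\ra^2\,.
\end{gathered}
\end{equation}
Let $\mathcal P$ be the set of unit vectors with nonnegative coordinates and $x(\bullet)>0$. Consider the flow
\begin{equation}\label{eq:treeflow}
\dot x_t=\nabla\sH(x_t)-z(t)x_t\,,\qquad z(t)=p\,\sH(x_t)\,,\qquad x_0=\mathbf 1_{\bullet}\,.
\end{equation}
It preserves the unit sphere, so it exists for all times, and $\frac{\rmd}{\rmd t}\sH(x_t)=\|\dot x_t\|^2$. Since $\nabla\sH$ preserves nonnegativity, Picard iteration for $e^{\int_0^tz}x_t$ shows that $x_t\in\mathcal P$. In particular $z\ge0$.

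The Cugliandolo--Kurchan equations at temperature $\tau\ge0$ ask for a symmetric function $C$ and a response function $R$ with $C(t,t)=R(t,t)=1$ and, for $s>t$,
\begin{align}
\partial_sR(s,t)&=-z(s)R(s,t)+\int_t^s\Sigma(s,u)R(u,t)\,\rmd u\,,\label{eq:R}\\
\partial_sC(s,t)&=-z(s)C(s,t)+\int_0^s\Sigma(s,u)C(u,t)\,\rmd u+\int_0^t\xi'(C(s,u))R(t,u)\,\rmd u\,,\label{eq:C}\\
z(s)&=\tau+p\int_0^s\xi'(C(s,u))R(s,u)\,\rmd u\,,\qquad \Sigma(s,u):=\xi''(C(s,u))R(s,u)\,.\label{eq:z}
\end{align}

\begin{lemma}\label{lem:response}
Let $C(s,t)=\la x_s,x_t\ra$. There is a continuous $R\ge0$ such that $(C,R,z)$ solves \eqref{eq:R}--\eqref{eq:z} with $\tau=0$, and for all $y\in\ell^2(\mathbb T)$,
\begin{equation}\label{eq:test}
\la x_s,\eta(y)\ra=\int_0^sR(s,u)\,\xi'(\la x_u,y\ra)\,\rmd u\,.
\end{equation}
\end{lemma}
\begin{proof}
With $C$ and $z$ given, solve the integrated form of \eqref{eq:R} by iteration. This produces a series of nonnegative continuous terms, dominated by $\sum_n\mathrm{Cat}_n(\omega(s-t))^{2n}/(2n)!$, where $\mathrm{Cat}_n$ is the Catalan number. Set $\tilde x_s=R(s,0)x_0+\int_0^sR(s,u)\eta(x_u)\rmd u$. By \eqref{eq:R}, \eqref{eq:gram} and $\eta'(x)^*x_0=0$,
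\[
\dot{\tilde x}_s=-z(s)\tilde x_s+\eta(x_s)+\int_0^s\Sigma(s,u)\tilde x_u\,\rmd u\,,\qquad
\eta'(x_s)^*\tilde x_s=\int_0^s\Sigma(s,u)x_u\,\rmd u\,.
\]
The difference $e_s=x_s-\tilde x_s$ therefore solves
\[
\dot e_s=-z(s)e_s+\eta'(x_s)^*e_s+\int_0^s\Sigma(s,u)e_u\,\rmd u\,,\qquad e_0=0\,,
\]
and so it vanishes. This gives \eqref{eq:test}, and the choice $y=x_s$ gives \eqref{eq:z}. Pairing the equation for $\tilde x_s$ with $x_t$ gives \eqref{eq:C}.
\end{proof}

We use the following theorem, proved for a soft spherical constraint in \cite{BDG2,DGM} and transferred to the sphere in \cite{Sellke}. We have rescaled time by a constant. Let $\tau>0$, and let $\bsigma^\tau$ solve \eqref{eq:flow} with the additional terms $-\tau\frac{N-1}{N}\bsigma^\tau_t\rmd t+\sqrt{2\tau}\,\mathsf P^\perp_{\bsigma_t^\tau}\rmd\bm B_t$, where $\mathsf P^\perp$ is the tangent projection and $\bm B$ is a standard Brownian motion. Then $\la\bsigma^\tau_s,\bsigma^\tau_t\ra/N\to C_\tau(s,t)$ in probability, where $(C_\tau,R_\tau)$ is the unique continuous solution of \eqref{eq:R}--\eqref{eq:z}.

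Let $\mathcal K_N$ be the closed convex set of tensors $\bG$ of injective norm at most $K\sqrt N$. For $K$ large it has probability at least $1-e^{-cN}$, by a net argument. On $\mathcal K_N$ we have $\|\nabla^kH_N\|_{\rm op}\le KN^{1-k/2}$ throughout the ball, for $0\le k\le3$.

\begin{lemma}\label{lem:limit}
The limits $C(s,t)$ and $E(t)$ of the introduction exist, and equal $\la x_s,x_t\ra$ and $\sH(x_t)$.
\end{lemma}
\begin{proof}
Fix a time horizon $t_*$, and start $\bsigma^\tau$ and $\bsigma$ at the same point. On $\mathcal K_N$ the vector field in \eqref{eq:flow} is $K$-Lipschitz. The inequalities of Doob and Gronwall give
\[
\E\big[\mathbf 1_{\mathcal K_N}\sup_{t\le t_*}\|\bsigma^\tau_t-\bsigma_t\|^2\big]\le K_{t_*}\tau N\,,\qquad \tau\le1\,.
\]
In integrated form, \eqref{eq:R}--\eqref{eq:z} is a Volterra system with polynomial nonlinearities. Let $(C,R)$ be as in Lemma~\ref{lem:response}, and apply Gronwall's inequality to $\sup_{t\le s'\le s}(|C_\tau-C|+|R_\tau-R|)(s',t)$ up to the first time it reaches $1$. This shows that it is $O(\tau)$ on $[0,t_*]$. Letting $N\to\infty$ and then $\tau\to0$ proves the claim for $C$.

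Next, $H_N(\bsigma_t)=H_N(\bsigma_0)+\int_0^t\|\dot{\bsigma}_u\|^2\rmd u$ and $H_N(\bsigma_0)/N\to0$. On $\mathcal K_N$ both $\dot\bsigma$ and $\ddot\bsigma$ have norm at most $K\sqrt N$, so
\[
\|\dot\bsigma_u\|^2/N=2h^{-2}\big(1-\la\bsigma_{u+h},\bsigma_u\ra/N\big)+O(h)\,.
\]
The same expansion holds for $x_u$. Let $N\to\infty$ and then $h\to0$.
\end{proof}

\section{The energy deficit of a degree distribution}\label{sec:deficit}

We show that a nearly optimal vector must spread its mass over many dyadic ranges of degrees. Let $\xi$ be any mixture, and let $(a_j)_{j\ge0}$ be nonnegative with sum $q\le1$. Put $q_j=a_0+\dots+a_j$, $q_{-1}=0$, and $b_m=q_{2^m-2}$ for $m\ge0$. Define $a'$ and $\mathcal B(a)$ by
\begin{equation}\label{eq:B}
\sum_ja'_j\rho^j=\rho\,\xi'\Big(\sum_ja_j\rho^j\Big)\,,\qquad \mathcal B(a)=\sum_j\sqrt{a_ja_j'}\,.
\end{equation}

\begin{lemma}\label{lem:deficit}
We have
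\[
\int_0^qw-\mathcal B(a)\ \ge\ \frac12\sum_{m\ge0}\int_{b_m}^{b_{m+1}}\big(w(u)^2-w(b_m)^2\big)\Big(\frac1{w(u)}-\frac1{w(b_{m+1})}\Big)\rmd u\,.
\]
\end{lemma}
\begin{proof}
If $a_j'>0$ then $q_{j-1}>0$, and
\[
2\sqrt{a_ja_j'}\le w(q_{j-1})a_j+a_j'/w(q_{j-1})\,.
\]
Since $w$ is nondecreasing, the first terms sum to at most $\int_0^qw$. To sum the second terms, let $j(u)=\min\{j:q_j\ge u\}$. This map pushes Lebesgue measure on $(0,q)$ forward to $a$, so
\[
\sum_j\frac{a_j'}{w(q_{j-1})}=\sum_kk\gamma_k^2\int_{(0,q)^{k-1}}\frac{\rmd u_1\cdots\rmd u_{k-1}}{w(q_{j(u_1)+\dots+j(u_{k-1})})}\,.
\]
Under the measure on the right, $u=\max_iu_i$ has density $\xi''(u)=w(u)^2$. The denominator is at least $w(u)$, which already gives the bound $\int_0^qw$.

Now suppose that $u\in(b_m,b_{m+1}]$ and that a second coordinate also exceeds $b_m$. Then two of the $j(u_i)$ are at least $2^m-1$. Their sum is at least $2^{m+1}-2$, so the denominator is at least $w(b_{m+1})$. These configurations contribute $\xi''(u)-\xi''(b_m)$ to the density of $u$. Subtracting this improvement proves the lemma.
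\end{proof}

We return to the pure model. Let $\Pi_n$ be the coordinate projection onto trees of degree at most $n$, with $\Pi_{-1}=0$. For a unit vector $x$ set
\[
\sD(x)=\Ealg-\sH(x)\,,\qquad a_j=\sum_{|T|=j}x(T)^2\,,\qquad q_j=\|\Pi_jx\|^2\,.
\]

\begin{lemma}\label{lem:spread}
For every unit vector $x$ and all $-1\le n<n'$,
\begin{equation}\label{eq:spread}
\big(q_{n'}^{p/6}-q_n^{p/6}\big)^3\le K\,\sD(x)\log^2\frac{2(n'+2)}{n+2}\,.
\end{equation}
In particular $\sD(x)>0$, and for $n\ge0$,
\begin{equation}\label{eq:low}
\|\Pi_nx\|^p\le K\,\sD(x)\log^2(n+2)\,.
\end{equation}
\end{lemma}
\begin{proof}
We have $a_j'=\sum_{|T|=j}\eta(x)(T)^2$, so $\sH(x)\le\mathcal B(a)$ by Cauchy--Schwarz. If $b_m=\theta b_{m+1}$, the $m$-th integral in Lemma~\ref{lem:deficit} equals
\[
\omega\, b_{m+1}^{p/2}\int_\theta^1(u^{p-2}-\theta^{p-2})(u^{1-p/2}-1)\,\rmd u\,.
\]
The last integral is continuous in $\theta\in[0,1]$, positive for $\theta<1$, and vanishes to exactly third order at $\theta=1$. It is therefore at least $c(1-\theta^{p/6})^3$. By H\"older's inequality, for $m<m'$,
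\[
\sD(x)\ge c\sum_{i=m}^{m'-1}\big(b_{i+1}^{p/6}-b_i^{p/6}\big)^3\ge c\,\frac{\big(b_{m'}^{p/6}-b_m^{p/6}\big)^3}{(m'-m)^2}\,.
\]
Take $m=\lfloor\log_2(n+2)\rfloor$ and $m'=\lceil\log_2(n'+2)\rceil$, so that $b_m\le q_n$ and $b_{m'}\ge q_{n'}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:energy}: Relaxation of the energy}\label{sec:energy}

The upper bound comes from a \L{}ojasiewicz inequality on the positive cone.

\begin{lemma}\label{lem:loj}
For $x\in\mathcal P$, the spherical gradient $v=\nabla\sH(x)-p\sH(x)x$ satisfies $\|v\|^2\ge c\,\sD(x)^{5/2}$.
\end{lemma}
\begin{proof}
Write $\sD=\sD(x)$ and $A=\eta'(x)/\omega$. The operator $A$ preserves nonnegativity, and by \eqref{eq:gram},
\[
v=\eta(x)+\omega A^*x-(2\omega-p\sD)x\,,\qquad A^*\eta(x)=\omega x\,,\qquad \|Au\|^2=\|u\|^2+(p-2)\la x,u\ra^2\,.
\]
Let $\beta_j=\la x,A^jx\ra$. These numbers are nonnegative, $\beta_0=1$, and for $j\ge1$,
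\[
\la v,A^jx\ra=\omega(\beta_{j-1}-2\beta_j+\beta_{j+1})+p\sD\beta_j\,.
\]
Set $n=\lceil2\pi\sqrt{\omega/(p\sD)}\,\rceil$. Since $p\sD\le2\omega$, we have $2\le n\le K\sD^{-1/2}$. Let $f_j=\sin^2(\pi j/n)$ for $0\le j\le n$, and $f_j=0$ otherwise. Put $u=\sum_jf_jA^jx$ and $B=\sum_{j=0}^n\beta_j\ge1$. As $f_0=f_n=0$, summation by parts gives
\[
\la v,u\ra=\sum_{j=0}^n\beta_j\big[\omega(f_{j-1}-2f_j+f_{j+1})+p\sD f_j\big]\,.
\]
The bracket equals $\omega f_1$ for $j\in\{0,n\}$, and $2\omega f_1+(p\sD-4\omega f_1)f_j$ otherwise. Our choice of $n$ ensures $p\sD\ge4\omega f_1$. Since every $\beta_j$ is nonnegative,
\begin{equation}\label{eq:vu}
\la v,u\ra\ge\omega f_1B\ge4\omega B/n^2\,.
\end{equation}

To bound $\|u\|$, define $u_n=0$ and $u_j=f_jx+Au_{j+1}$, so that $u_0=u$. We have $0\le\la x,u_j\ra=\sum_if_{i+j}\beta_i\le B$. Therefore
\[
\|u_j\|^2=\la x,u_j\ra^2-\la x,Au_{j+1}\ra^2+\|Au_{j+1}\|^2\le\|u_{j+1}\|^2+(p-1)B^2\,.
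\]
It follows that $\|u\|\le B\sqrt{(p-1)n}$. Together with \eqref{eq:vu} this gives $\|v\|\ge cn^{-5/2}\ge c\,\sD^{5/4}$.
\end{proof}

Since $D(t)=\sD(x_t)$ and $D'=-\|\dot x_t\|^2$, the lemma gives $(D^{-3/2})'\ge c$. Hence
\begin{equation}\label{eq:upper}
D(t)\le K(1+t)^{-2/3}\,.
\end{equation}

For the lower bound, let $\ell(T)=(p-2)|T|+1$ be the number of leaves of $T$. It is additive: $\ell([T_1,\dots,T_d])=\sum_i\ell(T_i)$. Write
\[
\mathcal M(t)=\sum_T\ell(T)x_t(T)^2\,,\qquad Q_n(t)=\|\Pi_nx_t\|^2\,.
\]

\begin{lemma}\label{lem:leaves}
We have $\mathcal M(t)\le\exp(2p\int_0^tD)$. Consequently there is $K_0\ge1$ such that
\begin{equation}\label{eq:tail}
1-Q_n(t)\le\frac{\exp(K_0(1+t)^{1/3})}{n+2}\,,\qquad n\ge-1\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\ell_m=\min(\ell,m)$, and let $\mathcal M_m$ be the corresponding mean. By \eqref{eq:treeflow},
\[
\frac12\mathcal M_m'=\sum_{T\ne\bullet}\Big(\ell_m(T)+\sum_i\ell_m(T_i)\Big)x_t(T)\,\eta(x_t)(T)-z\mathcal M_m\,.
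\]
We have $\ell_m(T_i)\le\ell_m(T)\le\sum_i\ell_m(T_i)$, and the second inequality gives $\sum_T\ell_m(T)\eta(x_t)(T)^2\le\omega^2\mathcal M_m$. By Cauchy--Schwarz, $\mathcal M_m'\le2p\omega\mathcal M_m$, so $\mathcal M$ is locally bounded. We may now let $m\to\infty$ in the integrated identity, by monotone convergence. Using additivity of $\ell$, we find that $\mathcal M$ is absolutely continuous and
\[
\frac12\mathcal M'=2\sum_T\ell(T)x_t(T)\eta(x_t)(T)-z\mathcal M\le(2\omega-z)\mathcal M=pD\mathcal M\,.
\]
Since $\mathcal M(0)=1$, the first claim follows. The second follows from \eqref{eq:upper} and Markov's inequality, because $\ell(T)\ge|T|+1$.
\end{proof}

By \eqref{eq:tail} there is $n$ with $Q_n(t)\ge1/2$ and $\log(n+2)\le K(1+t)^{1/3}$. Then \eqref{eq:low} gives $D(t)\ge c(1+t)^{-2/3}$. This proves Theorem~\ref{thm:energy}.

\section{Proof of Theorem~\ref{thm:aging}: Aging}\label{sec:aging}

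\paragraph{The upper bound.}
Let $\Lambda=K_0(1+t)^{1/3}$, $n_0=-1$, and $n_m=\lceil e^{m\Lambda}\rceil$ for $m\ge1$. Split $\la x_s,x_t\ra$ according to the ranges of degrees $(n_{m-1},n_m]$. Using \eqref{eq:low} at time $s$ and \eqref{eq:tail} at time $t$,
\[
C(s,t)\le\sum_{m\ge1}\sqrt{Q_{n_m}(s)\big(1-Q_{n_{m-1}}(t)\big)}\le K\sum_{m\ge1}\big(m^2\Lambda^2D(s)\big)^{1/p}e^{-m/2}\le K\Big(\frac{1+t}{1+s}\Big)^{2/(3p)}.
\]

\paragraph{Structure of nearly optimal vectors.}
The rest of the section proves the lower bound. Let $\Gamma_j$ be the coordinate projection onto trees $[T_1,\dots,T_d]$ with $\max_i|T_i|=j$. Such trees have degree greater than $j$. We have $\sum_{j\le n}\Gamma_j\eta(x)=\eta(\Pi_nx)$, and hence
\begin{equation}\label{eq:level}
\la\Gamma_j\eta(x),\Gamma_j\eta(y)\ra=\xi'(\la x,\Pi_jy\ra)-\xi'(\la x,\Pi_{j-1}y\ra)\,.
\end{equation}

\begin{lemma}\label{lem:near}
Let $x\in\mathcal P$, $\sD=\sD(x)$ and $w_j=w(q_j)$. For all $\delta>0$ and $n\ge0$:
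\begin{enumerate}
\item[(a)] $\sum_jw_j\|\Gamma_jx-\Gamma_j\eta(x)/w_j\|^2\le2\sD$.
\item[(b)] $\sum_{j:\,q_j\ge\delta}a_j^2\le K_\delta\sD$.
\item[(c)] $\la x,\eta(\Pi_nx)\ra\ge\Ealg\,q_n^{p/2}-K\sqrt{\sD}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I_1$ be the sum in (a). By \eqref{eq:level}, $\|\Gamma_j\eta(x)\|^2=\int_{q_{j-1}}^{q_j}w^2$. Expanding the squares in $I_1$ gives $2\sD=I_1+I_2+I_3$, where
\[
I_2=\sum_j\int_{q_{j-1}}^{q_j}\Big(w-\frac{w^2}{w_j}\Big)\,,\qquad I_3=\int_0^1w-\sum_jw_j\|\Gamma_jx\|^2\,.
\]
The integrands in $I_2$ are nonnegative. Also $I_3\ge0$, since $\sum_jw_j\|\Gamma_jx\|^2\le\sum_jw(q_{j-1})a_j$. This proves (a). If $q_j\ge\delta$, the integral over $[q_j-a_j/2,q_j]$ contributes at least $c_\delta a_j^2$ to $I_2$, which proves (b). Finally, by Cauchy--Schwarz,
\[
\sum_{j\le n}\la\Gamma_jx,\Gamma_j\eta(x)\ra\ge\sum_{j\le n}\frac{\|\Gamma_j\eta(x)\|^2}{w_j}-\sqrt{I_1\Ealg}\ge\int_0^{q_n}w-I_2-\sqrt{I_1\Ealg}\,.\qedhere
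\]
\end{proof}

The next lemma says that two nearly optimal vectors that overlap in high degrees are almost parallel in low degrees.

\begin{lemma}\label{lem:parallel}
Let $x,y\in\mathcal P$ satisfy $\sD(x),\sD(y)\le\sD\le\Ealg$. If the three numbers $\|\Pi_nx\|^2$, $\|\Pi_ny\|^2$ and $\la x,(1-\Pi_{n-1})y\ra$ are at least $\delta>0$, then
\[
\Big\|\frac{\Pi_nx}{\|\Pi_nx\|}-\frac{\Pi_ny}{\|\Pi_ny\|}\Big\|\le K_\delta\,\sD^{1/4}\,.
\]
\end{lemma}
\begin{proof}
Use tildes for the quantities associated with $y$. Let
\[
c_j=\la x,\Pi_jy\ra\,,\qquad \Delta_j=c_j-c_{j-1}\ge0\,,\qquad r_j=c_j/\sqrt{q_j\tilde q_j}\in[0,1]\,.
\]
Set $\hat x=\sum_{j\ge n}\Gamma_j\eta(x)/w_j$, and define $\hat y$ in the same way. By Lemma~\ref{lem:near}(a), $\hat x$ is within $K_\delta\sqrt\sD$ of $\sum_{j\ge n}\Gamma_jx$, and likewise for $\hat y$. Since $\sum_{j\ge n}\Gamma_j\le1-\Pi_{n-1}$,
\[
\|\hat x-\hat y\|^2\le\sum_{j\ge n}(a_j+\tilde a_j-2\Delta_j)+K_\delta\sqrt\sD\,.
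\]
On the other hand, \eqref{eq:level} and the convexity of $\xi'$ give
\[
\frac{\|\Gamma_j\eta(x)\|^2}{w_j^2}\ge a_j\Big(\frac{q_{j-1}}{q_j}\Big)^{p-2}\ge a_j-\frac{p\,a_j^2}{q_j}\,,\qquad
\frac{\la\Gamma_j\eta(x),\Gamma_j\eta(y)\ra}{w_j\tilde w_j}\le r_j^{p-2}\Delta_j\le r_j\Delta_j\,.
\]
By Lemma~\ref{lem:near}(b), $\|\hat x-\hat y\|^2\ge\sum_{j\ge n}(a_j+\tilde a_j-2r_j\Delta_j)-K_\delta\sD$. Comparing the two bounds,
\[
\sum_{j\ge n}(1-r_j)\Delta_j\le K_\delta\sqrt\sD\,.
\]
As $\sum_{j\ge n}\Delta_j\ge\delta$, some $j\ge n$ has $1-r_j\le K_\delta\sqrt\sD$. The unit vectors along $\Pi_jx$ and $\Pi_jy$ are then within $K_\delta\sD^{1/4}$ of each other. Their images under $\Pi_n$ have norm at least $\sqrt\delta$, and normalizing these images proves the claim.
\end{proof}

\paragraph{Persistence over a fraction of the age.}
Let $e_n(t)=\Pi_nx_t/\|\Pi_nx_t\|$. Consider a window $I=[t,(1+\theta)t]$ with $t\ge1$ and $0<\theta\le1$. By \eqref{eq:upper}, the length of the trajectory in this window satisfies
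\[
\int_I\|\dot x_u\|\,\rmd u\le\sqrt{\theta tD(t)}\le K\sqrt\theta\,t^{1/6}\,.
\]
Suppose that $\delta\le Q_n\le1/2$ throughout an interval $[u,u']\subseteq I$. Cut this interval into at most $1+K\sqrt\theta\,t^{1/6}$ pieces whose endpoints $x,y$ have overlap at least $3/4$. Then $\la x,(1-\Pi_{n-1})y\ra\ge1/4$, so by Lemma~\ref{lem:parallel} each piece changes $e_n$ by at most $K_\delta t^{-1/6}$. Hence
\begin{equation}\label{eq:drift}
\|e_n(u)-e_n(u')\|\le K_\delta\big(\sqrt\theta+t^{-1/6}\big)\,.
\end{equation}
To use this estimate we must prevent the mass in low degrees from disappearing during the window.

\begin{lemma}\label{lem:persist}
There is $\delta_0=\delta_0(p)>0$ with the following property. For every $\eps\in(0,1)$ there is $\theta\in(0,1]$ such that, for all large $t$, some $n_*\ge0$ satisfies
\[
Q_{n_*}(u)\ge\delta_0\quad\text{and}\quad\|e_{n_*}(u)-e_{n_*}(u')\|\le\eps\qquad\text{for all }u,u'\in I=[t,(1+\theta)t]\,.
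\]
In particular $C(u,u')\ge\delta_0/2$ on $I\times I$.
\end{lemma}
\begin{proof}
Let $\delta_0=2^{-k}$, with $k\ge4$ fixed below. Choose $\theta$ so that for large $t$ the right side of \eqref{eq:drift}, with $\delta=\delta_0$, is at most $\min(\eps,1/10)$. By Lemma~\ref{lem:near}(b), the increments $Q_n(u)-Q_{n-1}(u)$ are $o(1)$ as $t\to\infty$, uniformly in $n$ and $u\in I$. Let $n_*$ be the largest $n$ with $\max_IQ_n\le1/2$. Then $Q_{n_*}(u_0)\ge1/3$ for some $u_0\in I$. In view of \eqref{eq:drift}, it suffices to show that $Q_{n_*}\ge\delta_0$ on $I$.

Suppose not. By continuity there is $u_1\in I$ such that $Q_{n_*}(u_1)=\delta_0$ and $Q_{n_*}\ge\delta_0$ between $u_0$ and $u_1$. For $2\le i\le k-1$, let $n_i$ be the smallest $n$ with $Q_n(u_1)\ge2^{-i}$. Then $Q_{n_i}(u_1)=2^{-i}+o(1)$, and $n_*<n_{k-1}<\dots<n_2$ for large $t$.

Fix $2\le i\le k-2$. Move from $u_1$ towards $u_0$, and stop at the first time $v_i$ with $Q_{n_i}(v_i)=1/3$. Along the way $\delta_0\le Q_{n_i}\le1/3$, so $\|e_{n_i}(v_i)-e_{n_i}(u_1)\|\le1/10$. The ratio $Q_{n_{i+1}}/Q_{n_i}=\|\Pi_{n_{i+1}}e_{n_i}\|^2$ equals $1/2+o(1)$ at $u_1$, and is therefore at most $3/4$ at $v_i$. Thus $Q_{n_{i+1}}(v_i)\le1/4$. Applying \eqref{eq:spread} and \eqref{eq:upper} at time $v_i$ gives
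\[
\log(n_i+2)-\log(n_{i+1}+2)\ge c_1t^{1/3}
\]
for large $t$. On the other hand, \eqref{eq:tail} at time $u_1\le2t$ gives $\log(n_2+2)\le K_1t^{1/3}$. The constants $c_1,K_1$ depend only on $p$. Summing over $i$ yields $(k-3)c_1\le K_1$, which is false if we fix $k>3+K_1/c_1$.

The last claim follows from $C(u,u')\ge\la\Pi_{n_*}x_u,\Pi_{n_*}x_{u'}\ra\ge\delta_0(1-\eps^2/2)$.
\end{proof}

We now chain these windows. Suppose that $x,y,y'$ are points of the trajectory at times at least $t$, with $\la x,y\ra\ge\kappa$ and $\la y,y'\ra\ge\kappa'$ for fixed $\kappa,\kappa'>0$. Let $n$ and $n'$ be the first indices with $\la x,\Pi_ny\ra\ge\kappa/2$ and $\la y,\Pi_{n'}y'\ra\ge\kappa'/2$. By symmetry we may assume $n\le n'$. Both $\Pi_{n'}y$ and $\Pi_{n'}y'$ have norm at least $\kappa'/2$, and $\la y,(1-\Pi_{n'-1})y'\ra\ge\kappa'/2$. Lemma~\ref{lem:parallel} therefore gives $\Pi_{n'}y'=\zeta\,\Pi_{n'}y+o(1)$ as $t\to\infty$, with $\zeta\ge\kappa'/2$. It follows that
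\[
\la x,y'\ra\ge\la x,\Pi_{n'}y'\ra\ge\kappa\kappa'/4-o(1)\,.
\]
By induction on the number of windows,
\begin{equation}\label{eq:ratio}
\liminf_{t\to\infty}\ \min_{t\le s\le\lambda t}C(s,t)>0\qquad\text{for every }\lambda\ge1\,.
\end{equation}

\paragraph{Long-term memory.}
To turn \eqref{eq:ratio} into a power law, we show that the response at time $s$ gives positive weight to times that are a fraction of $s$.

\begin{lemma}\label{lem:memory}
There are $\vartheta_2\in(0,1)$ and $c_2>0$ such that $\int_0^{\vartheta_2s}R(s,u)\xi'(C(s,u))\,\rmd u\ge c_2$ for all large $s$.
\end{lemma}
\begin{proof}
Let $\alpha<\delta_0$ be a small positive constant. Apply Lemma~\ref{lem:persist} with $\eps=\sqrt\alpha/2$ to the window $I=[\vartheta_2s,s]$, where $\vartheta_2=1/(1+\theta)$. By \eqref{eq:test} with $y=x_s$,
\[
\int_IR(s,u)\,\rmd u\le\Ealg/\xi'(\delta_0/2)\,.
\]
Let $n\le n_*$ be the first index with $Q_n(s)\ge\alpha$, so that $Q_n(s)\le2\alpha$ for large $s$. For $u\in I$,
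\[
\|\Pi_nx_u\|\le\|\Pi_ne_{n_*}(u)\|\le\|\Pi_ne_{n_*}(s)\|+\eps\le2\sqrt{\alpha/\delta_0}\,,
\]
and hence $\la x_u,\Pi_nx_s\ra\le3\alpha/\sqrt{\delta_0}$. For earlier times we use $\la x_u,\Pi_nx_s\ra\le C(s,u)$. Lemma~\ref{lem:near}(c), together with \eqref{eq:test} for $y=\Pi_nx_s$, now gives
\[
\Ealg\,\alpha^{p/2}-o(1)\le\int_0^{\vartheta_2s}R(s,u)\xi'(C(s,u))\,\rmd u+K\alpha^{p-1}\,.
\]
Since $p-1>p/2$, the claim follows by taking $\alpha$ small.
\end{proof}

We have $\xi''\ge\xi'$ on $[0,1]$ and $z\le2\omega$. By \eqref{eq:C} and Lemma~\ref{lem:memory}, there is $s_1\ge1$ such that $g(s)=C(s,0)$ satisfies
\begin{equation}\label{eq:delay}
g'(s)\ge-2\omega g(s)+c_2\min_{[0,\vartheta_2s]}g\,,\qquad s\ge s_1\,.
\end{equation}
Fix $\nu>0$ so that $\frac{c_2}2\big(\frac2{1+\vartheta_2}\big)^\nu\ge2\omega$. Let $\underline g(s)=\kappa(1+s)^{-\nu}$, with $\kappa>0$ chosen so that $g>\underline g$ on $[0,s_1]$. At a first contact time $s>s_1$ we would have $g'(s)\le\underline g'(s)<0$. But $\underline g(\vartheta_2s)\ge(\frac2{1+\vartheta_2})^\nu\underline g(s)$, so \eqref{eq:delay} would give $g'(s)\ge0$. Hence $g>\underline g$ at all times. Since $g(s)=x_s(\bullet)$,
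\begin{equation}\label{eq:crude}
C(s,u)\ge x_s(\bullet)x_u(\bullet)\ge\kappa^2(1+s)^{-\nu}(1+u)^{-\nu}\,.
\end{equation}
This proves the lower bound of Theorem~\ref{thm:aging} when $t$ is bounded. By \eqref{eq:test} with $y=x_s$, it also shows that $\int_0^sR(s,u)\rmd u$ grows at most polynomially in $s$.

For large $t$ we must discard the distant past from Lemma~\ref{lem:memory}. Let $0<\vartheta_1<\vartheta_2$ and $n=\lceil\exp(2K_0(1+\vartheta_1s)^{1/3})\rceil$. By \eqref{eq:tail}, $\max_{u\le\vartheta_1s}\|(1-\Pi_n)x_u\|$ decays faster than any power of $s$. Moreover,
\[
\xi'(C(s,u))\le\xi'(\la x_u,\Pi_nx_s\ra)+\omega^2\|(1-\Pi_n)x_u\|\,.
\]
Therefore, by \eqref{eq:test},
\[
\int_0^{\vartheta_1s}R(s,u)\xi'(C(s,u))\,\rmd u\le\la x_s,\eta(\Pi_nx_s)\ra+o(1)\le\sqrt p\,Q_n(s)^{d/2}+o(1)\,.
\]
By \eqref{eq:low} and \eqref{eq:upper}, $Q_n(s)^{p/2}\le K\vartheta_1^{2/3}+o(1)$. We can thus fix $\vartheta_1$ so that for all large $s$,
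\[
\int_{\vartheta_1s}^{\vartheta_2s}\Sigma(s,u)\,\rmd u\ge c_2/2\,.
\]
Now let $t$ be large and $g(s)=C(s,t)$. By \eqref{eq:ratio}, $g\ge g_0$ on $[t,t/\vartheta_1]$, with $g_0>0$ independent of $t$. For $s\ge t/\vartheta_1$, equation \eqref{eq:C} gives
\[
g'(s)\ge-2\omega g(s)+\frac{c_2}2\min_{[\vartheta_1s,\vartheta_2s]}g\,.
\]
The same first-contact argument yields $C(s,t)\ge\frac{g_0}2\big(\frac{1+t}{1+s}\big)^\nu$ for all $s\ge t$. This completes the proof of Theorem~\ref{thm:aging}.

\section{Proof of Theorem~\ref{thm:stable}: Stable algorithms}\label{sec:stable}

\paragraph{The energy bound.}
Let $\xi$ be a general mixture, and put $y=\mA_N(\bG)/\sqrt N$. For a square-integrable function $F$ of $\bG$, write $F^{(j)}$ for its Hermite component of degree $j$. These degrees will play the role of the degrees of trees. Define
\[
\phi=(\phi_k)_{k=2}^P\,,\qquad \phi_k=\gamma_k\sqrt k\,y^{\otimes(k-1)}\,,\qquad a_j^N=\E\|y^{(j)}\|^2\,,\qquad a'^N_{j+1}=\E\|\phi^{(j)}\|^2\,.
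\]
Then $\sum_ja_j^N\le1$, $\sum_ja'^N_{j+1}\le\xi'(1)$, and $\sum_jja_j^N=\E\|\nabla y\|_F^2\le L^2$.

Consider a family $\psi=(\psi_k)$ of random tensors, with $\psi_k$ of order $k-1$. For $i\le N$ define $U_i\psi\in\R^M$ by
\[
(U_i\psi)_J=\frac1{\sqrt{kN}}\sum_{r=1}^k\mathbf 1\{J_r=i\}\,\psi_k(J\setminus r)\,,\qquad J\in[N]^k\,,
\]
where $J\setminus r$ is $J$ with its $r$-th entry deleted. Let $(W\psi)_i=\sum_J(g_J-\partial_J)(U_i\psi)_J$ be its Gaussian divergence. The operator $W$ raises the Hermite degree by one. Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\frac1N\E H_N(\mA_N(\bG))=\sum_i\E\la\nabla y_i,U_i\phi\ra=\sum_{j\ge0}\E\la y^{(j+1)},W\phi^{(j)}\ra\,.
\end{equation}
Let $\psi$ have pure Hermite degree $j$. Integrating by parts twice,
\[
\E\|W\psi\|^2=\E\sum_i\|U_i\psi\|^2+\E\sum_i\sum_{J,J'}\partial_{J'}(U_i\psi)_J\,\partial_J(U_i\psi)_{J'}\,.
\]
Expand the first sum over pairs of positions $r,r'$. The pairs $r=r'$ give $\|\psi\|^2$. A pair $r\ne r'$ forces $J_r=J_{r'}$, and contributes at most $\|\psi_k\|^2/(kN)$ by Cauchy--Schwarz. So the first sum is at most $(1+P/N)\|\psi\|^2$. Writing $(I,i)_r$ for the multi-index $I$ with $i$ inserted at position $r$, the second sum equals
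\[
\frac1N\sum_{k,r,k',r'}\sum_{i,I,I'}\frac{\partial_{(I',i)_{r'}}\psi_k(I)}{\sqrt k}\cdot\frac{\partial_{(I,i)_r}\psi_{k'}(I')}{\sqrt{k'}}\le\frac PN\|\nabla\psi\|_F^2\,,
\]
again by Cauchy--Schwarz. Since $\E\|\nabla\psi\|_F^2=j\,\E\|\psi\|^2$, we obtain
\[
\E\|W\psi\|^2\le\big(1+P(j+1)/N\big)\E\|\psi\|^2\,.
\]
Inserting this in \eqref{eq:ibp},
\begin{equation}\label{eq:finite}
\frac1N\E H_N(\mA_N(\bG))\le\sum_{j\ge1}\sqrt{a_j^Na_j'^N}+L\sqrt{P\xi'(1)/N}\,.
\end{equation}

Pass to a subsequence that attains the limit superior in \eqref{eq:price} and along which $a_j^N\to a_j$ for each $j$. Let $\bG_\rho$ be a $\rho$-correlated copy of $\bG$, with $0\le\rho<1$. The overlap $O_\rho=\la y(\bG),y(\bG_\rho)\ra$ is an $O(L/\sqrt N)$-Lipschitz function of independent Gaussians, so its variance tends to zero. Also,
\[
\E O_\rho=\sum_ja_j^N\rho^j\,,\qquad \E\,\xi'(O_\rho)=\sum_ja'^N_{j+1}\rho^j\,.
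\]
By the continuity theorem for generating functions, $a_j'^N\to a_j'$, with $a'$ as in \eqref{eq:B}. The tails of the sum in \eqref{eq:finite} are uniformly small, because $\sum_jja^N_j\le L^2$. Hence the left side of \eqref{eq:price} is at most $\mathcal B(a)$. By Fatou's lemma, $\sum_jja_j\le S:=S(\mA)$.

If $q=\sum_ja_j\le3/4$, then Lemma~\ref{lem:deficit} gives $\mathcal B(a)\le\int_0^{3/4}w$, and we are done. Otherwise, Markov's inequality gives $b_m\ge1/2$ for $m=\lceil\log_2(4S+4)\rceil$. Put $\bar b_i=\max(b_i,1/4)$. By our assumption on $\xi$, both $w$ and $w'$ are bounded below by positive constants on $[1/4,1]$. Lemma~\ref{lem:deficit} and H\"older's inequality then give
\[
\Ealg-\mathcal B(a)\ge c\sum_{i<m}(\bar b_{i+1}-\bar b_i)^3\ge\frac{c}{64\,m^2}\,.
\]
This proves \eqref{eq:price}.

\paragraph{The sensitivity of gradient flow.}
Consider the pure model, and fix $t\ge1$ and $\bsigma_0$. For $\bG\in\mathcal K_N$, the Jacobian $\bm J_u=\partial\bsigma_u/\partial\bG$ solves
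\[
\dot{\bm J}_u=\Big(\nabla^2H_N(\bsigma_u)-z_N(u)-\frac pN\bsigma_u\nabla H_N(\bsigma_u)^{\top}\Big)\bm J_u+\bm F_u\,,\qquad \bm J_0=0\,.
\]
Here $z_N(u)=pH_N(\bsigma_u)/N$, and $\bm F_u$ is the derivative in $\bG$ of the vector field in \eqref{eq:flow}. It satisfies $\|\bm F_u\|_{\rm op}\le2p$. It follows that $\|\bm J_u\|_{\rm op}\le e^{Ku}$. Let $\mA_N$ be the Euclidean projection onto the convex set $\mathcal K_N$, followed by the map $\bG\mapsto\bsigma_t$. This is a Lipschitz algorithm. Its expected energy tends to $E(t)$, because $\max|H_N|/N$ over the ball is bounded in $L^2$. The bound $\log(2+S(\mA))\ge ct^{1/3}$ follows from \eqref{eq:price} and \eqref{eq:upper}.

For the reverse bound, fix $\eps>0$. With probability tending to one, at every point of the sphere the matrix $\mathsf P^\perp\nabla^2H_N\mathsf P^\perp$ has at most $\eps N$ eigenvalues above $2\omega+\eps$. This follows from the net argument of \cite{Subag}. At a fixed point the matrix is a GOE matrix with spectral edge $2\omega$, so it has more than $\eps N$ eigenvalues above $2\omega+\eps/2$ with probability at most $e^{-c_\eps N^2}$. On $\mathcal K_N$ it suffices to check $e^{K_\eps N}$ points.

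Since $\bsigma_u^\top\bm J_u=0$, on this event and on $\mathcal K_N$ we have
\[
\frac{\rmd}{\rmd u}\|\bm J_u\|_F^2\le2\big(2\omega+\eps-z_N(u)\big)\|\bm J_u\|_F^2+K\eps Ne^{2Ku}+K\sqrt N\|\bm J_u\|_F\,.
\]
By Lemma~\ref{lem:limit}, $2\omega-z_N(u)\to pD(u)$ in probability. Apply Gronwall's inequality to $(1+\|\bm J_u\|_F^2/N)^{1/2}$, and let $N\to\infty$ and then $\eps\to0$. The exceptional events do not contribute to $S(\mA)$, since $\|\nabla\mA_N\|_F^2/N\le e^{2Kt}$ almost everywhere. We obtain
\[
\sqrt{1+S(\mA)}\le(1+Kt)\exp\Big(p\int_0^tD(u)\,\rmd u\Big)\le\exp(Kt^{1/3})\,.
\]
This completes the proof of Theorem~\ref{thm:stable}.

\end{document}
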